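\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumitem,mathpazo}
\usepackage[all]{xy}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{teoalpha}{Theorem}
\renewcommand{\theteoalpha}{\Alph{teoalpha}}
\newtheorem{pro}{Proposition}[section]
\newtheorem{lem}[pro]{Lemma}
\newtheorem{cor}[pro]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[pro]{Remark}
\newenvironment{alphabetize}{\begin{enumerate}[label=(\alph*)]}{\end{enumerate}}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\TT}{\mathbb T}
\newcommand{\DD}{\mathbb D}
\newcommand{\HH}{\mathbb H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cR}{\mathcal R}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\tN}{\widetilde N}
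\newcommand{\Yo}{Y^\circ}
\newcommand{\rel}{\mathrm{rel}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\pr}{pr}

\title{Strong coniveau does not specialize}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth complex projective variety of dimension $n$. An integral cohomology class on $X$ has coniveau at least $c$ if it is supported in codimension $c$, and strong coniveau at least $c$ if it is pushed forward from a smooth projective variety of dimension $n-c$. We show that strong coniveau can drop at a special fiber of a smooth projective family, which answers a question of Benoist and Ottem. For $c\ge 2$ this happens in every degree $k$ with $2c<k<n+c$, and so these are exactly the degrees in which the two filtrations can differ. In particular, they can differ on third homology in every dimension $n\geq 4$, in contrast with results of Voisin and Tian for rationally connected varieties.
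\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective variety of dimension $n$. All varieties are over $\C$, and (co)homology has integral coefficients unless others are displayed. There are two natural ways to say that a cohomology class on $X$ comes from a variety of smaller dimension.

Recall that the \emph{coniveau} subgroup $N^cH^k(X)$ consists of the classes which vanish on the complement of a closed algebraic subset of codimension at least $c$. The \emph{strong coniveau} subgroup $\tN^cH^k(X)$ is generated by the images of the Gysin maps $f_*$, where $f\colon V\to X$ is a morphism and $V$ is smooth and projective of dimension at most $n-c$. (After multiplying $V$ by a projective space, one may take $\dim V=n-c$.) There is an inclusion
\begin{equation}\label{E:inclusion}
\tN^cH^k(X)\subseteq N^cH^k(X),
\end{equation}
which has finite index by a theorem of Deligne \cite[Cor.~8.2.8]{deligne}.

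There are two ranges in which \eqref{E:inclusion} is an equality for elementary reasons. If $k\le 2c$, then both groups are zero or both are the group of algebraic classes. If $k\ge n+c$, then both are all of $H^k(X)$, by the Lefschetz theorem for a smooth complete intersection of codimension $c$. The range of interest is therefore $2c<k<n+c$.

Benoist and Ottem \cite{BO} discovered that \eqref{E:inclusion} can be strict. They give examples for all $c\ge1$ and $k>2c$, with restrictions on $n$, including a fourfold for $(k,c)=(3,1)$ and a fivefold for $(k,c)=(4,1)$. Scavia and Suzuki \cite{SS} extended these examples to $\ell$-adic cohomology, and Ottem and Rennemo \cite{OR} found Fano examples. In each of these works the obstruction to strong coniveau is topological, and so is constant in smooth families. Benoist and Ottem ask \cite[\S7]{BO} whether strong coniveau specializes: if $\cX\to\Delta$ is a smooth projective family over a smooth connected curve, and if $\alpha\in H^k(\cX)$ has strong coniveau at least $c$ on every fiber $X_t$ with $t\neq0$, must the same hold on $X_0$?

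Meanwhile, the known results at the upper end $k=n+c-1$ of the range have pointed towards equality. In this degree the quotient of the two groups in \eqref{E:inclusion} is a stable birational invariant, written $N_{i-1}H_i/\tN_{i-1}H_i$ with $i=2n-k$. Scavia and Suzuki note that it vanishes in every example known to them \cite[Lem.~2.10 and the comment following it]{SS}. The first case, $i=3$, concerns families of one-cycles. Here Voisin \cite{voisinconiveau} proved that the two filtrations agree modulo torsion if $X$ is rationally connected, and Tian \cite{tian} proved their equality for varieties which are separably rationally connected in codimension one; see also the recent work of Tian and Xu \cite{tianxu}.

The purpose of this paper is to show that the specialization question has a negative answer throughout the range of interest, as soon as $c\ge2$.

\begin{teoalpha}\label{T:main}
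Let $n$, $k$, $c$ and $q$ be integers with $c\ge2$, $2c<k<n+c$ and $q\ge2$. Then there exist a smooth connected pointed curve $(\Delta,0)$, a smooth projective family $\cX\to\Delta$ of connected $n$-folds, and a class $\alpha\in H^k(\cX)$ with the following properties.
\begin{alphabetize}
\item For every $t\ne0$, the restriction $\alpha_t$ lies in $\tN^cH^k(X_t)$.
\item The class $\alpha_0$ lies in $N^cH^k(X_0)$ but not in $\tN^cH^k(X_0)$. More precisely, there is a homomorphism $\mu\colon H^k(X_0)\to\Z/q$ which kills $\tN^cH^k(X_0)$ and sends $\alpha_0$ to $1$. If $k$ is odd, then $\mu$ also kills all torsion classes.
\end{alphabetize}
\end{teoalpha}

Consequently, for $c\ge2$, the inclusion \eqref{E:inclusion} is an equality for all smooth projective $n$-folds if and only if $k\le2c$ or $k\ge n+c$. For every $i\ge3$, the invariant $N_{i-1}H_i/\tN_{i-1}H_i$ is nonzero on some variety of dimension $i+1$. Since $(X_0,\alpha_0)$ is a deformation of $(X_t,\alpha_t)$, no topological obstruction detects these examples. Our method does not treat $c=1$, and in particular it leaves open the case of $H^3$ of a threefold.

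The obstruction we use is the following. Call an integral class of degree $k$ on a smooth variety \emph{pure} if its image in rational cohomology lies in the lowest step $W_k$ of the weight filtration.

\begin{teoalpha}\label{T:extension}
Let $n\geq 4$, and let $Y\subset\PP^N$ be an integral projective variety of dimension $n+1$ with finitely many singular points. Let $\Yo$ be its smooth locus. If $d$ is sufficiently large and $X\subset \Yo$ is a very general section of $Y$ by a hypersurface of degree $d$, then every class in $\tN^2H^{n+1}(X)$ is the restriction of a pure class in $H^{n+1}(\Yo,\Z)$.
\end{teoalpha}

We prove this in \S\ref{S:extension}. The extension is first constructed with rational coefficients, by adapting to isolated singularities the connectivity theorem of Nori \cite{nori}, which grew out of the Green--Voisin theorem \cite{green}. (See \cite{DFM} for earlier work on cycles on hypersurface sections of such varieties.) Its integrality is then tested on small real tori, which can be moved off any given subvariety; this last fact is familiar from the theory of amoebas. The use of degenerations of very general hypersurfaces to obtain integral obstructions goes back to Koll\'ar \cite{kollar}. In \S\ref{S:application} we construct varieties $Y$ on which a class of coniveau at least $2$ violates the conclusion of Theorem~\ref{T:extension}, deduce Theorem~\ref{T:main}, and record a consequence for the Walker Abel--Jacobi map.

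\section{Strong coniveau on very general hypersurface sections}
\label{S:extension}

Let $Y\subset\PP^N$ be as in Theorem~\ref{T:extension}, and let $\Sigma=Y\smallsetminus\Yo$. Put $\Gamma=H^0(\PP^N,\cO(d))$. For $s\in\Gamma$, let $X_s\subset Y$ be its zero scheme, and let $B\subset\Gamma$ be the open set where $X_s$ is a smooth divisor contained in $\Yo$. For a morphism $T\to B$, we write $\cX_T\subset\Yo\times T$ for the corresponding family. Throughout, $d$ is large in terms of $Y\subset\PP^N$ alone.

\subsection{Connectivity}

We follow Nori's argument \cite{nori}, keeping track of local cohomology along $\Sigma$. Let $\cM$ be the kernel of the evaluation map $\Gamma\otimes\cO_{\PP^N}\to\cO(d)$.

\begin{lem}\label{L:vanishing}
Let $F$ be a coherent sheaf on $Y$ which is locally free on $\Yo$, and let $a\ge0$. Put $G=F\otimes\bigwedge^a\cM^\vee\otimes\cO(-d)$. If $d\gg0$, then $H^i(\Yo,G)=0$ for $i<n$, and $H^n(\Yo,G)\to H^{n+1}_\Sigma(Y,G)$ is injective.
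\end{lem}

\begin{proof}
View $F$ and $G$ as sheaves on $\PP^N$, and let $\omega=\omega_{\PP^N}$. The bundle $\cM$ is $1$-regular for every $d$, so tensoring with $\bigwedge^a\cM$ raises regularity by at most $a$ \cite[Prop.~1.8.9]{lazarsfeld}. Hence, for $d\gg0$, none of the sheaves
\[
\mathcal Ext^b(G,\omega)=\mathcal Ext^b(F,\omega)\otimes\textstyle\bigwedge^a\cM\otimes\cO(d)
\]
has higher cohomology, and $\Ext^b(G,\omega)=H^0(\mathcal Ext^b(G,\omega))$. If $b\ge N-n$, this sheaf is supported on $\Sigma$, and so its space of sections is the sum of its stalks. By Serre duality and local duality, $H^i_\Sigma(Y,G)\to H^i(Y,G)$ is therefore bijective for $i\le n$. The lemma follows from the long exact sequence of local cohomology.
\end{proof}

\begin{pro}\label{P:nori}
Suppose $d\gg0$. For every smooth morphism $T\to B$ with $T$ quasi-projective, the restriction map $H^k(\Yo\times T,\Q)\to H^k(\cX_T,\Q)$ is bijective for $k\le2n-2$.
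\end{pro}

\begin{proof}
Replacing $T$ by an affine space bundle over it \cite{jouanolou}, we may assume that $T$ is affine. Then $A=(Y\times T)\smallsetminus\cX_T$ is an affine neighborhood of $\Sigma\times T$. Let $A^\circ=A\smallsetminus(\Sigma\times T)$. Call a coherent sheaf $G$ on $\Yo\times T$ \emph{good} if $H^i(\Yo\times T,G)=0$ for $i<n$ and $H^n(\Yo\times T,G)\to H^n(A^\circ,G)$ is injective.

The external product of a sheaf as in Lemma~\ref{L:vanishing} with a vector bundle on $T$ is good. Indeed, this follows from the K\"unneth formula, since the map to local cohomology along $\Sigma\times T$ factors through the cohomology of $A^\circ$. Moreover, an extension of good sheaves which splits over $A^\circ$ is good.

Let $\Omega^p_\rel$ be the kernel of $\Omega^p_{\Yo\times T}\to\Omega^p_{\cX_T}$. We claim that $\Omega^p_\rel$ is good for $p\le2n-1$. Omitting pullbacks from the notation, choose a splitting $\Omega^1_T\cong(\Gamma^\vee\otimes\cO)\oplus\Omega^1_{T/B}$. The derivative of the universal equation along $T$ embeds $\cO(-d)$ in $\Omega^1_T$ on $Y\times T$, with quotient
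\[
Q\cong\cM^\vee\oplus\Omega^1_{T/B}.
\]
The morphism $\cX_T\to\Yo$ is smooth, with relative cotangent bundle $Q|_{\cX_T}$. Filtering forms by the number of factors which come from $\Yo$, we obtain a filtration of $\Omega^p_\rel$ with graded pieces $\Omega^{p-j}_{\Yo}\otimes K^j$, where $K^j=\ker(\Omega^j_T\to\bigwedge^jQ|_{\cX_T})$. This filtration splits over $A^\circ$, where $\Omega^p_\rel$ is the sheaf of forms on a product. There is also an exact sequence
\[
0\longrightarrow\textstyle\bigwedge^{j-1}Q\otimes\cO(-d)\longrightarrow K^j\longrightarrow\bigwedge^jQ\otimes\cO(-d)\longrightarrow0
\]
of vector bundles on all of $Y\times T$, and it splits over the affine scheme $A$. The claim now follows from Lemma~\ref{L:vanishing}, applied to the finitely many sheaves $F=\Omega^i_Y$ and integers $a\le2n-1$. Since $\Omega^p_\rel\to\Omega^p_{\Yo\times T}$ is an isomorphism over $A^\circ$, we conclude that, for $p\le 2n-1$,
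\begin{equation}\label{E:coherent}
H^i(\Omega^p_\rel)=0\ \text{ for } i<n,\qquad\text{and}\qquad H^n(\Omega^p_\rel)\hookrightarrow H^n(\Omega^p_{\Yo\times T}).
\end{equation}

We use two facts from mixed Hodge theory. First, for a smooth variety, or a pair consisting of a smooth variety and a smooth divisor, $F^pH^k$ lies in the image of the hypercohomology $\HH^k$ of the algebraic de Rham complex truncated to degrees $\ge p$. This is seen by restricting from a logarithmic compactification. Second, by Hodge symmetry, a mixed Hodge structure with weights $\ge w$ and with $F^{\lceil w/2\rceil}=0$ is zero.

The group $H^k(\Yo\times T,\cX_T;\Q)$ has weights $\ge k-1$. If $k\le2n-2$ and $p=\lfloor k/2\rfloor$, then $k-p<n$, and so $\HH^k(\Omega^{\ge p}_\rel)=0$ by \eqref{E:coherent}. Thus this relative group vanishes for $k\le2n-2$.

It remains to prove surjectivity for $k=2n-2$. We have $\HH^{2n-1}(\Omega^{\ge n}_\rel)=0$, so that $\HH^{2n-1}(\Omega^{\ge n-1}_\rel)$ injects into $H^n(\Omega^{n-1}_\rel)$. By the second half of \eqref{E:coherent}, it therefore injects into $\HH^{2n-1}(\Omega^{\ge n-1}_{\Yo\times T})$. It follows that
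\[
\HH^{2n-2}(\Omega^{\ge n-1}_{\Yo\times T})\longrightarrow\HH^{2n-2}(\Omega^{\ge n-1}_{\cX_T})
\]
is surjective. The cokernel of restriction in degree $2n-2$ thus has $F^{n-1}=0$. Since its weights are $\ge2n-2$, it is zero.
\end{proof}

\subsection{Thimbles}

The groups $H_{n+1}(\Yo,X_s)$ form a local system on $B$. The closure of the set of $s\in\Gamma$ for which $X_s$ is singular at a point of $\Yo$ is an irreducible hypersurface, the discriminant. At a general point of it, $X_s$ misses $\Sigma$ and has a single ordinary double point. If $\mathbb B$ is a small ball around this point and $s'\in B$ is close to $s$, then $H_{n+1}(\mathbb B,\mathbb B\cap X_{s'})\cong\Z$. By a \emph{thimble} we mean the image of a generator in $H_{n+1}(\Yo,X_{s'})$, or any parallel transport of this image.

We recall two facts from Picard--Lefschetz theory \cite[\S\S6--7]{lamotke}. They concern only hypersurfaces which miss $\Sigma$, and so the singularities of $Y$ play no role in them. Since the discriminant is irreducible, any two thimbles in $H_{n+1}(\Yo,X_s)$ are conjugate, up to sign, under $\pi_1(B,s)$. And for each thimble $\theta$, the corresponding loop around the discriminant acts on $H_{n+1}(\Yo,X_s)$ by
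\begin{equation}\label{E:PL}
\Theta\longmapsto\Theta\pm(\partial\Theta\cdot\partial\theta)\,\theta,
\end{equation}
where the intersection number is taken in $X_s$.

\begin{lem}\label{L:thimbles}
Let $s\in B$.
\begin{alphabetize}
\item The group $H_{n+1}(\Yo,X_s)$ is generated by thimbles.
\item Let $\Theta\in H_{n+1}(\Yo,X_s)$. If $\partial\Theta\cdot\kappa=\pm1$ for some $\kappa$ in the kernel of $H_n(X_s)\to H_n(\Yo)$, then the $\pi_1(B,s)$-orbit of $\Theta$ generates $H_{n+1}(\Yo,X_s)$.
\end{alphabetize}
\end{lem}

\begin{proof}
For (a), let $s_\infty\in\Gamma$ be general among the forms which vanish on $\Sigma$. Its zero scheme $X_\infty$ is smooth away from $\Sigma$. We may take $s$ general with respect to $s_\infty$; write $X=X_s$. Then $X$ is transverse to $X_\infty$, and the line $s+\C s_\infty$ meets the discriminant only at general points. No hypersurface on this line meets $\Sigma$. Therefore
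\[
\widehat Y=\{(y,\lambda)\in Y\times\C:(s+\lambda s_\infty)(y)=0\}
\]
is smooth, lies in $\Yo\times\C$, and is proper over $\C$ with nondegenerate critical points. Consequently $H_{n+1}(\widehat Y,X)$ is generated by thimbles \cite[\S5]{lamotke}. The inclusion of $(Y\smallsetminus X_\infty,X\smallsetminus X_\infty)$ in $(\Yo,X)$ factors through $(\widehat Y,X)$, so it is enough to see that the last term of the Gysin sequence
\[
H_{n+1}(Y\smallsetminus X_\infty,X\smallsetminus X_\infty)\longrightarrow H_{n+1}(\Yo,X)\longrightarrow H_{n-1}(X_\infty\smallsetminus\Sigma,X_\infty\cap X)
\]
vanishes. By Lefschetz duality this term is $H^{n+1}(X_\infty\smallsetminus X,\Sigma)=H^{n+1}(X_\infty\smallsetminus X)$. It is zero because $X_\infty\smallsetminus X$ is affine of dimension $n$ \cite{hamm}.

For (b), let $I$ be the subgroup generated by the orbit of $\Theta$. The ideal $\{m\in\Z:m\theta\in I\}$ does not depend on the thimble $\theta$, and by \eqref{E:PL} it contains every $\partial\Theta\cdot\partial\theta$. By (a), $\kappa$ is an integral combination of classes $\partial\theta$. The ideal therefore contains $1$, and $I$ contains every thimble.
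\end{proof}

\subsection{Vanishing tori}\label{SS:tori}

Fix $y\in\Yo$. Choose linear forms $\ell,\ell_0,\dots,\ell_n$ such that the functions $z_i=\ell_i/\ell$ are local coordinates centered at $y$. Let $Y_1\subset\Yo$ be an affine neighborhood of $y$ on which $\ell$ is invertible, $z=(z_0,\dots,z_n)$ is \'etale, and $z^{-1}(0)=\{y\}$. After rescaling the $\ell_i$, there is a relatively compact analytic neighborhood $\DD\subset Y_1$ of $y$ which $z$ identifies with the unit polydisc. Fix a norm on $\Gamma$. For $\sigma\in\Gamma$ with $\|\sigma\|\le1$, and $\tau\in\C$, put
\begin{equation}\label{E:arc}
s(\sigma,\tau)=\ell^d\Bigl(z_0\cdots z_n-\sum_{i=0}^nz_i^{n+2}-\tau\Bigr)+\tau^2\sigma\in\Gamma.
\end{equation}
Consider the $n$-dimensional simplex
\[
\mathsf A=\Bigl\{a\in\R^{n+1}:\ \sum a_i=1,\ \ a_i\ge\tfrac2{2n+3}\text{ for all }i\Bigr\},
\]
and note that $(n+2)a_i>1$ on $\mathsf A$. For $a\in\mathsf A$, the substitution $z_i=|\tau|^{a_i}\eta_i$ turns the equation $s(\sigma,\tau)=0$ on $\DD$ into
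\[
\eta_0\cdots\eta_n-\tau/|\tau|+o(1)=0\qquad(\tau\to0),
\]
uniformly in $\sigma$, in $a$, and in $|\eta_i|\le2$. By Rouch\'e's theorem there is $\tau_0>0$ with the following property: if $0<|\tau|\le\tau_0$ and $|\eta_1|=\dots=|\eta_n|=1$, then the equation has exactly one root $\eta_0$ with $|\eta_0|<2$, and this root is simple and close to $\tau/(|\tau|\eta_1\cdots\eta_n)$. These roots sweep out an oriented real $n$-torus
\[
\TT(\sigma,\tau,a)\subset X_{s(\sigma,\tau)}\cap\DD,
\]
which varies continuously with $(\sigma,\tau,a)$. As $\DD$ is contractible, the fundamental class of this torus $\TT$ is the boundary of a unique class in $H_{n+1}(\DD,\TT)$. Let
\[
\Theta(\sigma,\tau)\in H_{n+1}(\Yo,X_{s(\sigma,\tau)})
\]
be the image of that class. It does not depend on $a$, and it is a flat section on the locus where $s(\sigma,\tau)\in B$.

\begin{lem}\label{L:tori}
Let $B'\subset B$ be a dense Zariski open subset. There is a $\sigma$ such that, for all sufficiently small $\tau\ne0$, the form $s(\sigma,\tau)$ lies in $B'$ and the $\pi_1(B)$-orbit of $\Theta(\sigma,\tau)$ generates $H_{n+1}(\Yo,X_{s(\sigma,\tau)})$.
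\end{lem}

\begin{proof}
Let $\tau_1\in(0,\tau_0]$ be a regular value of the polynomial $z_0\cdots z_n-\sum z_i^{n+2}$, and let
\[
\kappa=\Bigl\{z\in\R_{>0}^{n+1}:z_0\cdots z_n-\sum z_i^{n+2}=\tau_1\Bigr\}.
\]
On $\kappa$ we have $z_0\cdots z_n\ge\tau_1$ and $(\max z_i)^{n+1}>(\max z_i)^{n+2}$. Hence $\kappa$ is a compact oriented $n$-manifold in the complex manifold $X_{s(0,\tau_1)}\cap\DD$.

Fix $a\in\mathsf A$. A common point of $\kappa$ and $\TT(0,\tau_1,a)$ must have $\eta_1=\dots=\eta_n=1$. The corresponding root $\eta_0$ is real, because it is unique, and it is close to $1$. So there is exactly one common point. Near it, $z_1,\dots,z_n$ are coordinates on the hypersurface, in which $\kappa$ is the real locus and the torus is a product of circles centered at the origin. The intersection is therefore transverse.

If $\sigma$ is small, then $\kappa$ deforms to a cycle in $X_{s(\sigma,\tau_1)}\cap\DD$ whose intersection number with $\TT(\sigma,\tau_1,a)$ is still $\pm1$. This cycle bounds in $\DD$. We may choose such a $\sigma$ with $s(\sigma,\tau_1)\in B'$, and Lemma~\ref{L:thimbles}(b) then applies to $\Theta(\sigma,\tau_1)$. Finally, $s(\sigma,\tau)\in B'$ for all but finitely many $\tau$, and $\Theta(\sigma,\tau)$ is a parallel transport of $\Theta(\sigma,\tau_1)$.
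\end{proof}

\subsection{The extension theorem}

We use Saito's mixed Hodge modules \cite{saito}, with their six operations, nearby cycles and decomposition theorem. Our convention is that a variation of Hodge structure sits in degree zero.

\begin{proof}[Proof of Theorem~\ref{T:extension}]
Let $\Bbbk\subset\C$ be a countable algebraically closed field over which $Y\subset\PP^N$ is defined. We prove the theorem for each $s\in B$ which lies on no proper closed subset defined over $\Bbbk$. Let $f\colon V\to X_s$ be a morphism, with $V$ smooth and projective of dimension $n-2$. We must show that every class in $f_*H^{n-3}(V)$ is the restriction of a pure class.
\medskip

\noindent\textbf{Step 1: Spreading out.}
By the choice of $s$, the morphism $f$ is a fiber of a $T$-morphism $f\colon\mathcal V\to\cX_T$, where $T$ is irreducible and smooth over $B$, and $p\colon\mathcal V\to T$ is smooth and projective. In $H^{n+1}(X_t)$, both $f_*H^{n-3}(V_t)$ and the restrictions of the pure classes form local systems over $T$. The desired inclusion may therefore be checked at any point of $T$, and we may replace $T$ by any nonempty locally closed subvariety. In this way we arrange that $T$ is connected and finite \'etale over a dense open subset $B'\subset B$.

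Put $U_t=X_t\smallsetminus f(V_t)$. After shrinking $B'$, the triples $(\Yo,X_t,U_t)$ form a topologically locally trivial family over $T$.
\medskip

\noindent\textbf{Step 2: A flat rational extension.}
Let $\LL=R^{n-3}p_*\Q(-2)$, a variation of Hodge structure of weight $n+1$. Let $\mathcal H$ be the admissible variation of mixed Hodge structure with fibers $H^{n+1}(\Yo,U_t;\Q)$. We construct a morphism
\[
w\colon\LL\longrightarrow\mathcal H
\]
whose composite with restriction to $H^{n+1}(X_t,U_t;\Q)$ is the Gysin map with supports in $f(V_t)$.

Write $\cR(\Yo)$, $\cR(X,U)$, and so on, for the complexes of mixed Hodge modules on $T$ whose stalks compute the cohomology of $\Yo$, of $(X_t,U_t)$, and so on. The relative complexes are direct images of shifted cones of restriction maps $\Q\to\iota_*\Q$. These cones are functorial, since $\Hom(\Q[1],\iota_*\Q)=0$. We have a morphism of distinguished triangles
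\[
\xymatrix@R-0.6pc{
\cR(\Yo,U)\ar[r]\ar[d]&\cR(X,U)\ar[r]\ar[d]&\cR(\Yo,X)[1]\ar@{=}[d]\\
\cR(\Yo)\ar[r]&\cR(X)\ar[r]&\cR(\Yo,X)[1].
}
\]
By the decomposition theorem, $\LL[-n-1]$ is a direct summand of $Rp_*\Q(-2)[-4]$. The Gysin map thus gives a morphism $g\colon\LL[-n-1]\to\cR(X,U)$. It suffices to lift $g$ to $\cR(\Yo,U)$ and take cohomology sheaves. By the diagram, such a lift exists if the composite $\LL[-n-1]\to\cR(X)$ lifts to $\cR(\Yo)$.

For any complex $\mathcal F$ of mixed Hodge modules on $T$, there is a natural exact sequence
\[
0\to\Ext^1\bigl(\Q,H^n(T,\LL^\vee\otimes\mathcal F)\bigr)\to\Hom(\LL[-n-1],\mathcal F)\to\Hom\bigl(\Q,H^{n+1}(T,\LL^\vee\otimes\mathcal F)\bigr)\to0,
\]
whose outer terms are computed in polarizable mixed Hodge structures. So it is enough to show that
\begin{equation}\label{E:twisted}
H^i(T,\LL^\vee\otimes\cR(\Yo))\longrightarrow H^i(T,\LL^\vee\otimes\cR(X))
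\end{equation}
is bijective for $i\le n+1$. A polarization identifies the local system underlying $\LL^\vee$ with $R^{n-3}p_*\Q$, which is a direct summand of $Rp_*\Q[n-3]$. By the projection formula and smooth base change, \eqref{E:twisted} is then a direct summand of
\[
H^{i+n-3}(\Yo\times\mathcal V,\Q)\longrightarrow H^{i+n-3}(\cX_{\mathcal V},\Q).
\]
Since $\mathcal V\to B$ is smooth and $i+n-3\le2n-2$, this map is bijective by Proposition~\ref{P:nori}.
\medskip

\noindent\textbf{Step 3: The extension vanishes on the classes bounded by tori.}
Let $\Lambda_t\subset H_{n+1}(\Yo,U_t;\Z)$ be the subgroup which pairs to zero with $w(\LL_t)$, and let $\overline\Lambda_t$ be its image in $H_{n+1}(\Yo,X_t;\Z)$. These groups form local systems on $T$. Choose $\sigma$ as in Lemma~\ref{L:tori}. We claim that $\Theta(\sigma,\tau)\in\overline\Lambda_t$ for all small $\tau\neq 0$ and all $t\in T$ above $s(\sigma,\tau)$.

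Over a small punctured $\tau$-disc, the covering $T\to B'$ becomes a disjoint union of punctured discs. Fix one of these branches. By flatness, it suffices to prove the claim at one of its points. The branch lies on an irreducible algebraic curve, and defines a valuation $v$ on the function field $K$ of that curve, which we normalize by $v(\tau)=1$. Since $\dim f(V_K)<n$, some nonzero polynomial
\[
h=\sum_mh_mz^m\in K[z_1,\dots,z_n]
\]
vanishes on $f(V_K)\cap (Y_1)_K$. Choose a rational point $a\in\mathsf A$ at which the numbers $v(h_m)+\sum_{i\geq 1} m_ia_i$, for $h_m\ne0$, are distinct. This only excludes finitely many hyperplanes in $\mathsf A$.

Substitute $\tau=\rho^e$, with $e$ sufficiently divisible, and put $b_i=ea_i\in\Z$. We obtain a smooth curve $R$ on which $\rho$ is regular with a single, simple, zero $o$, and a morphism $R\smallsetminus\{o\}\to T$ which parametrizes our branch near $o$. Now set $z_i=\rho^{b_i}\zeta_i$. After dividing by a function on $R$ and shrinking $R$, we can turn $h$ into a polynomial $h'$ in $\zeta_1,\dots,\zeta_n$ with regular coefficients, whose value at $o$ is a nonzero monomial. We may also assume that $h'$ vanishes on $f(V_t)\cap Y_1$ over all of $R\smallsetminus\{o\}$.

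In $Y_1\times R\times\mathbb G_m^{n+1}$, consider the subscheme given by
\[
z_i=\rho^{b_i}\zeta_i\quad(0\le i\le n),\qquad
\zeta_0\cdots\zeta_n-1-\sum_i\rho^{(n+2)b_i-e}\zeta_i^{n+2}+\rho^e\sigma/\ell^d=0.
\]
The last equation is $s(\sigma,\tau)/(\tau\ell^d)=0$, and the exponents of $\rho$ in it are positive. The fiber over $o$ is $\{y\}\times\{\zeta_0\cdots\zeta_n=1\}$. Along this fiber the subscheme is smooth over $R$, and $h'$ is invertible. Let $\cG$ be the open part where both conditions hold, and let $\iota\colon\cG\to\Yo\times R$ be the projection. Then $\cG_o\cong\mathbb G_m^n$ is contracted to $y$, while each other fiber $\cG_\rho$ is an open subset of the corresponding $U_t$.

For small $\rho$, the compact torus of $\cG_o$ deforms to $\TT=\TT(\sigma,\rho^e,a)\subset\cG_\rho$. In particular $\TT\subset U_t$. The class in $H_{n+1}(\DD,\TT)$ which defines $\Theta(\sigma,\rho^e)$ therefore gives a lift
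\[
\widetilde\Theta\in H_{n+1}(\Yo,U_t;\Z)
\]
of $\Theta(\sigma,\rho^e)$. We show that $\widetilde\Theta\in\Lambda_t$ by comparing weights.

Let $\psi$ denote nearby cycles with respect to $\rho$, and let $\mathcal K=\operatorname{Cone}(\Q_{\Yo\times R}\to R\iota_*\Q_{\cG})[-1]$. There are morphisms of mixed Hodge structures
\begin{equation}\label{E:limit}
\psi\mathcal H\to H^{n+1}(\psi R\pr_{R*}\mathcal K)\to H^{n+1}\bigl((\psi\mathcal K)_y\bigr)\cong H^n\bigl((\psi R\iota_*\Q)_y\bigr)\to H^n(\cG_o,\Q)=\Q(-n).
\end{equation}
The first is restriction from $U_t$ to $\cG_\rho$. The second is the base change map for $\pr_R$, followed by restriction to $y$. The isomorphism holds because $\psi\Q_{\Yo\times R}=\Q_{\Yo}$. The last is the base change map for $\iota$; here we use that $\cG$ is smooth over $R$ and that $\cG_o$ maps to $y$. (The base change maps exist in mixed Hodge modules: factor the morphism as an open immersion followed by a proper map, use adjunction for the former, and commute $\psi$ with the latter.)

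Topologically, the third group in \eqref{E:limit} is $H^{n+1}(\mathbb B,\mathbb B\cap\cG_\rho;\Q)$, where $\mathbb B$ is a small ball around $y$ and $\rho$ is much smaller still. The map from it to $H^n(\cG_o,\Q)$ is evaluation on a chain in $\mathbb B$ bounded by $\TT$. Thus \eqref{E:limit} is, up to sign, evaluation on $\widetilde\Theta$.

On the other hand, $\psi\LL$ is the limit mixed Hodge structure on $H^{n-3}(V_t,\Q)(-2)$. Its weights are at most $2(n-3)+4=2n-2$ \cite{steenbrink}, and so it has no nonzero morphism to $\Q(-n)$. Hence \eqref{E:limit} kills the image of $\psi w$. This says that $\widetilde\Theta\in\Lambda_t$, and proves the claim.

It follows that
\begin{equation}\label{E:generate}
\overline\Lambda_t=H_{n+1}(\Yo,X_t;\Z)\quad\text{for all }t\in T.
\end{equation}
Indeed, fix a small $\tau\neq 0$. Any path in $B$ from $s(\sigma,\tau)$ to the image of $t$ can be deformed into $B'$, and then lifted to a path in $T$ which ends at $t$. The claim applies at the starting point of the lift, whichever point above $s(\sigma,\tau)$ that may be. So $\overline\Lambda_t$ contains every parallel transport of $\Theta(\sigma,\tau)$ along a path in $B$, and these classes generate by Lemma~\ref{L:tori}.
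\medskip

\noindent\textbf{Step 4: Integrality.}
Fix $t\in T$ and $\beta\in H^{n-3}(V_t,\Z)$. Represent the Gysin image of $\beta$ by a singular cocycle $\gamma\in C^{n+1}(X_t,U_t;\Z)$. Since restriction of cochains is surjective, $w(\beta)$ is represented by a cocycle $\omega\in C^{n+1}(\Yo,U_t;\Q)$ with $\omega|_{X_t}=\gamma$. The reduction of $\omega$ modulo $\Z$ vanishes on $X_t$, and so defines an element of
\[
H^{n+1}(\Yo,X_t;\Q/\Z)=\Hom\bigl(H_{n+1}(\Yo,X_t;\Z),\Q/\Z\bigr).
\]
This element vanishes on $\overline\Lambda_t$, and is therefore zero by \eqref{E:generate}. Consequently there is a cochain $\chi\in C^n(\Yo,X_t;\Q)$ such that $\omega-\delta\chi$ is integral. The class of $\omega-\delta\chi$ in $H^{n+1}(\Yo,\Z)$ restricts to $f_*\beta$. Rationally it is the image of $w(\beta)$, and it is pure because $\LL$ has weight $n+1$.
\end{proof}

\section{Application to specialization and cycles}
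\label{S:application}

Fix $q\ge2$. To apply Theorem~\ref{T:extension}, we need a class of high coniveau on $\Yo$ which is distinguished modulo $q$ from all pure classes, even after restriction to $X$. We first find the analogous phenomenon on a curve and on a surface, and then raise the dimension.

\subsection{Classes which vanish on a resolution}

The curve below is in the spirit of an example in the introduction of \cite{voisinconiveau}.

\begin{lem}\label{L:seed}
Let $j\in\{1,2\}$. There exist a smooth connected projective variety $S$ of dimension $j+1$, a class $x\in H^j(S,\Z/q)$, a smooth connected affine pointed curve $(\Delta,0)$, and a smooth divisor $\mathcal Z\subset S\times\Delta$, flat over $\Delta$, such that
\begin{alphabetize}
\item $Z_t$ is smooth and connected for $t\ne0$, and $Z_0$ is integral with isolated singularities;
\item $x$ pulls back to zero on a resolution $\nu\colon\widetilde Z\to Z_0$ which is an isomorphism over the smooth locus; and
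\item $\langle x,\epsilon\rangle=1$ for some $\epsilon\in H_j(Z_0,\Z)$.
\end{alphabetize}
If $j=1$, then $x$ is the reduction of an integral class.
\end{lem}

\begin{proof}
Suppose $j=1$. Let $E'$ be an elliptic curve with a point $g$ of order $q$, let $E=E'/\langle g\rangle$, and let $S=E\times\PP^1$. Let $x$ be the pullback of the class of the covering $E'\to E$; it lifts to an integral class. The Weierstrass function $\wp$ of $E'$ is not invariant under any nonzero translation. Hence the map $E'\to S$, $p\mapsto(\bar p,\wp(p))$, is the normalization of its image $Z_0$, and (b) holds. If $2p=-g$, then $p$ and $p+g$ have the same image in $S$. A path from $p$ to $p+g$ therefore gives a loop $\epsilon$ as in (c). Finally, $\cO(Z_0)$ is the external product of a line bundle of degree $2$ on $E$ with $\cO(q)$. It is ample and globally generated, and we take for $\mathcal Z$ an open part of a general pencil through $Z_0$.

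Now suppose $j=2$. Let $Z_0\subset\PP^3$ be the quartic $v_0F_3+F_4=0$, where $F_3$ and $F_4$ are general forms of degrees $3$ and $4$ in $v_1,v_2,v_3$. Its only singularity is an ordinary triple point. Blowing up this point gives a resolution $\widetilde Z$, which is $\PP^2$ blown up in the twelve points $F_3=F_4=0$. The exceptional curve $E$ of $\nu$ is the elliptic curve $F_3=0$. Since $H_1(\widetilde Z)=0$, there is an exact sequence
\[
H_2(\widetilde Z)\longrightarrow H_2(Z_0)\longrightarrow H_1(E)\longrightarrow0.
\]
A surjection $H_1(E)\to\Z/q$ thus gives a class $x_0\in H^2(Z_0,\Z/q)$ which satisfies (b) and (c). It remains to extend $x_0$ to a smooth projective threefold which has $Z_0$ as a fiber.

Let $\Pi$ be the projective space of quartic surfaces. By proper base change, $x_0$ extends to a section of the second direct image of $\Z/q$ over a connected affine \'etale neighborhood $(\Pi',o)$ of $[Z_0]$. Let $\overline\Pi\supset\Pi'$ be the normalization of $\Pi$ in the function field of $\Pi'$, and let $C\subset\overline\Pi$ be a general complete intersection curve of high degree through $o$. Then $C$ is smooth and connected. The singular quartics which have anything other than a single node form a subset of codimension at least $2$ in $\Pi$. So, away from $o$, the fibers of the family of quartics over $C$ are smooth or have one node. The total space is smooth along $Z_0$, because the tangent direction of $C$ at $o$ is general.

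Let $C'\to C$ be a connected double cover which is \'etale over $o$ and ramified over every point with a nodal fiber. Let $S_0\to C'$ be the resulting family of quartics. Its singularities have local analytic equations $u_1u_2=u_3^2-t^{2b}$, with $b\ge1$. Blowing up the ideals $(u_1,u_3-t^b)$ gives a compact complex manifold $S'$ in which the nodal fibers are simultaneously resolved \cite{atiyah}. The map $\varphi\colon S'\to C'$ is a submersion away from the fibers over the two preimages of $o$. Thus $R^2\varphi_*\Z/q$ is locally constant away from these two points, and our section, which is defined on a Zariski neighborhood of them, extends over $C'$. All fibers of $\varphi$ are simply connected, so $R^1\varphi_*\Z/q=0$. By the Leray spectral sequence, the section comes from a class in $H^2(S',\Z/q)$.

The ideals $(u_1,u_3-t^b)$ are invertible away from the singular points of $S_0$. By blow-ups over these points, we may resolve $S_0$ and make the ideals invertible. The result is a smooth projective threefold $S$ which maps to $S'$; let $x$ be the pullback of our class. Take for $0$ a preimage of $o$, for $\Delta\subset C'$ a small Zariski neighborhood of $0$, and for $\mathcal Z$ the graph of $S\to C'$ over $\Delta$.
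\end{proof}

\subsection{The Cayley trick}\label{SS:cayley}

Given $n\ge4$, write
\[
n=j+2r-3,\qquad j\in\{1,2\},\quad r\ge3,
\]
and take the data of Lemma~\ref{L:seed}. We use the classical device of replacing the zero locus of a section of a vector bundle by a hypersurface in its projectivization.

Let $M=S\times(\PP^1)^{r-1}$. For $t\in\Delta$, consider the rank $r$ bundle
\[
\mathcal E_t=\cO_S(Z_t)\oplus\bigoplus_{i=1}^{r-1}\pr_i^*\cO_{\PP^1}(q)
\]
on $M$, with the section $(g_0,g_1,\dots,g_{r-1})$, where $g_0$ defines $Z_t$ and each other $g_i$ is a fixed binary form with $q$ distinct roots. The zero locus $Z'_t$ is a disjoint union of copies of $Z_t$. We identify $Z_t$ with one fixed copy.

Let $\pi\colon P_t\to M$ be the bundle of one-dimensional quotients of $\mathcal E_t$, and let $\xi=c_1(\cO_{P_t}(1))$. Our section defines a hypersurface $Y_t\subset P_t$ of class $\xi$ and dimension $n+1$, given in fiber coordinates by $\sum v_ig_i=0$. It contains $D_t=\pi^{-1}(Z'_t)$ in codimension $r-1$. At a singular point of $Y_t$, all the $g_i$ vanish and $\sum v_i\,dg_i=0$. This forces $v_1=\dots=v_{r-1}=0$ and $dg_0=0$. Hence $Y_t$ is smooth for $t\ne0$, and $Y_0$ has finitely many singular points. In particular $Y_0$ is normal; being connected, it is integral.

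Pullback along the projective bundle $D_t\to Z'_t$, followed by the inclusion of $D_t$ in $Y_t$, gives morphisms of mixed Hodge structures (up to a twist)
\[
\pi^!\colon H_m(Z'_t)\longrightarrow H_{m+2r-2}(Y_t).
\]

\begin{lem}\label{L:cayley}
For all $t$ and $m$, the map $\pi^!$ is injective, and $H_{m+2r-2}(Y_t)$ is generated by the image of $\pi^!$ together with classes $a\cap[Y_t]$, where $a\in H^*(P_t)$.
\end{lem}

\begin{proof}
Drop the index $t$, and put $k=m+2r-2$. Pullback gives a morphism of long exact sequences in Borel--Moore homology:
\[
\xymatrix@C-0.8pc@R-0.6pc{
H_{m+1}(M)\ar[r]\ar[d]&H^{BM}_{m+1}(M\smallsetminus Z')\ar[r]\ar[d]^\sim&H_m(Z')\ar[r]\ar[d]^{\pi^!}&H_m(M)\ar[r]\ar[d]&H^{BM}_m(M\smallsetminus Z')\ar[d]^\sim\\
H_{k+1}(P)\ar[r]&H^{BM}_{k+1}(P\smallsetminus Y)\ar[r]&H_k(Y)\ar[r]&H_k(P)\ar[r]&H^{BM}_k(P\smallsetminus Y).
}
\]
The marked arrows are isomorphisms because $P\smallsetminus Y$ is an affine space bundle over $M\smallsetminus Z'$. By the projective bundle formula, $H_*(M)$ injects into $H_*(P)$, and $H_*(P)$ is generated by this subgroup and by $\xi\cap H_*(P)$. The latter consists of the images of the classes $a\cap[Y]$, and so restricts to zero on $P\smallsetminus Y$. Both assertions follow by a diagram chase.
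\end{proof}

Poincar\'e duality identifies $H^{n+1}(Y_0^\circ)$ with $H^{BM}_{n+1}(Y_0^\circ)=H_{n+1}(Y_0)$. It takes the pure classes to those whose rational image lies in $W_{-n-1}$. Define
\[
\lambda\colon H_{n+1}(Y_0)\longrightarrow\Z/q,\qquad\lambda(\beta)=\langle x\,\xi^{r-1},\beta\rangle.
\]

\begin{lem}\label{L:lambda}
We have $\lambda(\pi^!\epsilon)=1$, and $\lambda$ vanishes on all pure classes.
\end{lem}

\begin{proof}
The projection formula gives $\lambda(\pi^!\epsilon')=\langle x,\epsilon'\rangle$ for all $\epsilon'\in H_j(Z'_0)$, whence the first assertion.

The total Chern class of $\mathcal E_0$ is $1+[Z_0]$ modulo $q$, so $\xi^r\equiv[Z_0]\,\xi^{r-1}$. The class $x\cdot[Z_0]$ on $S$ is the Gysin image of $\nu^*x=0$. Therefore $x\,\xi^r=0$, and $\lambda$ kills every class $a\cap[Y_0]$.

Now let $\beta$ be pure, and use Lemma~\ref{L:cayley} to write $\beta=\pi^!\epsilon'+a\cap[Y_0]$. The second summand is pure, and hence so is the first. As $\pi^!$ is injective and strict for the weight filtration, $\epsilon'$ lies rationally in $W_{-j}H_j(Z'_0,\Q)$. This is the image of $H_j(\widetilde Z',\Q)$, where $\widetilde Z'\to Z'_0$ is the resolution induced by $\nu$ \cite[Prop.~8.2.5]{deligne}. The cokernel of $H_j(\widetilde Z')\to H_j(Z'_0)$ embeds in $H_{j-1}$ of the preimage of the singular points. That preimage is a finite set if $j=1$ and a curve if $j=2$, and so the cokernel is torsion-free. Thus $\epsilon'$ comes from $H_j(\widetilde Z',\Z)$, and $\lambda(\beta)=\langle x,\epsilon'\rangle=0$ by Lemma~\ref{L:seed}(b).
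\end{proof}

\subsection{Failure of specialization}

\begin{proof}[Proof of Theorem~\ref{T:main}]
In the first three steps we treat the case $c=2$ and $k=n+1$, where $n\ge4$, using the notation of \S\ref{SS:cayley}.
\medskip

\noindent\textbf{Step 1: The family and the class.}
The $P_t$, $Y_t$ and $D_t$ are the fibers of projective families $\mathcal P\supset\mathcal Y\supset\mathcal D$ over $\Delta$. If $L$ is a sufficiently ample line bundle on $M$, then $\cO_{\mathcal P}(1)\otimes L^{\otimes q}$ embeds $\mathcal P$ in some $\PP^N\times\Delta$. The hyperplane class is congruent to $\xi$ modulo $q$.

Choose $d\equiv1\pmod q$ large enough that Theorem~\ref{T:extension} applies to $Y_0\subset\PP^N$. Let $s$ be a very general form of degree $d$, and let $\cX\subset\mathcal Y$ be its zero scheme. Then $X_0$ is smooth, lies in $Y_0^\circ$, and meets $D_0$ properly. We may also assume that $s=0$ is transverse to $D_t$ for one $t\ne0$. After shrinking $\Delta$ around $0$, the family $\cX$ is smooth over $\Delta$, and $\cX\cap\mathcal D$ is smooth over $\Delta\smallsetminus\{0\}$.

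For $t\ne0$, the Lefschetz theorem gives $H^{n+1}(X_t)=H_{n-1}(X_t)\cong H_{n-1}(Y_t)$. By Lemma~\ref{L:cayley}, this group is generated by classes from $H^*(P_t)$ and from $H_{j-2}(Z'_t)$. Monodromy acts trivially on both, since $j\le2$ and $Z_t$ is connected. The local system $H^{n+1}(X_t)$ on $\Delta$ is therefore constant. Since $\Delta$ is an affine curve, the Leray spectral sequence shows that $H^{n+1}(\cX)\to H^{n+1}(X_0)$ is surjective. Regard $\pi^!\epsilon$ as a class in $H^{n+1}(Y_0^\circ)$, and choose $\alpha\in H^{n+1}(\cX)$ with
\[
\alpha_0=(\pi^!\epsilon)|_{X_0}.
\]

\noindent\textbf{Step 2: The special fiber.}
The class $\alpha_0$ is supported on $X_0\cap D_0$, and so has coniveau at least $r-1\ge2$. Define
\[
\mu\colon H^{n+1}(X_0)\longrightarrow\Z/q,\qquad\mu(\gamma)=\pm\int_{X_0}x\,\xi^{r-2}\,\gamma.
\]
The divisor $X_0\subset Y_0$ has class $\xi$ modulo $q$. Hence, with the appropriate sign, $\mu(\beta|_{X_0})=\lambda(\beta)$ for all $\beta\in H^{n+1}(Y_0^\circ)$. By Lemma~\ref{L:lambda} we have $\mu(\alpha_0)=1$, and by the same lemma and Theorem~\ref{T:extension}, $\mu$ kills $\tN^2H^{n+1}(X_0)$. If $n+1$ is odd, then $j=1$ and $x$ lifts to an integral class. In that case $\mu$ lifts to a homomorphism to $\Z$, and so it kills torsion. This proves (b).
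\medskip

\noindent\textbf{Step 3: The other fibers.}
Let $\Delta'\subset\Delta$ be a small disc around $0$, and let $t\in\Delta'\smallsetminus\{0\}$. The group $H_j(\mathcal Z_{\Delta'},Z_t)$ is the sum of the reduced homology groups of degree $j-1$ of the Milnor fibers at the singular points of $Z_0$. These vanish \cite{milnor}. So there is a class $\epsilon_t\in H_j(Z_t)$ with the same image as $\epsilon$ in $H_j(\mathcal Z_{\Delta'})$. Consider the composite
\[
H_j(\mathcal Z_{\Delta'})\xrightarrow{\ \pi^!\ }H_{n+1}(\mathcal Y_{\Delta'})\longrightarrow H_{n-1}(\cX_{\Delta'}),
\]
where the second map is intersection with the submanifold $\cX_{\Delta'}$ of the smooth locus of $\mathcal Y_{\Delta'}$. It is compatible with the corresponding maps on each fiber, and each fiber of $\cX_{\Delta'}$ is a deformation retract of $\cX_{\Delta'}$. It follows that $\alpha_t=(\pi^!\epsilon_t)|_{X_t}$.

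Thus $\alpha_t$ lies in the image of $H_{n-1}(X_t\cap D_t)$. These images form a local system on $\Delta\smallsetminus\{0\}$, so the same is true for every $t\ne0$. Since $X_t\cap D_t$ is smooth and projective of codimension $r-1\ge2$ in $X_t$, this proves (a).
\medskip

\noindent\textbf{Step 4: The general case.}
Suppose $c\ge2$ and $2c<k<n+c$. Put $n'=k-2c+3$ and $m=n-n'$. Our inequalities say that $n'\ge4$ and $m\ge c-2$. Let $(\cX',\alpha',\mu')$ be the example just constructed in relative dimension $n'$, and let $h$ be the hyperplane class of $\PP^m$. Set
\[
\cX=\cX'\times\PP^m,\qquad\alpha=\alpha'\times h^{c-2},\qquad\mu(\gamma)=\mu'\bigl(\pr_{X'_0*}(\gamma\cdot h^{m-c+2})\bigr).
\]
Taking products with a linear subspace of codimension $c-2$ shows that $\alpha_0$ has coniveau at least $c$, and that $\alpha_t$ has strong coniveau at least $c$ for $t\ne0$. We have $\mu(\alpha_0)=1$. If $k$ is odd, then so is $n'+1$, and $\mu$ kills torsion.

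Finally, let $\gamma=f_*\beta$, where $f\colon V\to X'_0\times\PP^m$ and $V$ is smooth and projective of dimension $n-c$. By Bertini's theorem, the preimage $V'\subset V$ of a general linear subspace of codimension $m-c+2$ is empty or smooth of dimension $n'-2$. The class $\pr_{X'_0*}(\gamma\cdot h^{m-c+2})$ is the Gysin image of $\beta|_{V'}$. It lies in $\tN^2H^{n'+1}(X'_0)$, and so $\mu(\gamma)=0$.
\end{proof}

\subsection{An application to the Walker Abel--Jacobi map}

Walker \cite{walker} showed that the Abel--Jacobi map on algebraically trivial cycles of codimension $i$ lifts to a regular homomorphism with values in the abelian variety $J^i_W(X)$ whose first homology is $N^{i-1}H^{2i-1}(X)$ modulo torsion. Thus a smooth connected projective pointed variety $(T,t_0)$ and a cycle $Z\in\CH^i(T\times X)$ determine a morphism $T\to J^i_W(X)$, which sends $t$ to the image of $Z_t-Z_{t_0}$. For one-cycles on a rationally connected variety, Voisin \cite{voisinrep} proved that some such family induces an isomorphism $\Alb(T)\cong J_W^{n-1}(X)$. This fails in general.

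\begin{cor}\label{C:walker}
Let $3\le i\le n-1$ and $q\ge2$. There exist a smooth projective $n$-fold $X$ and an isogeny $J'\to J^i_W(X)$ of degree $q$ such that, for every $(T,t_0,Z)$ as above, the morphism $T\to J^i_W(X)$ lifts to $J'$. In particular, $\Alb(T)\to J^i_W(X)$ is never an isomorphism.
\end{cor}

\begin{proof}
Apply Theorem~\ref{T:main} with $c=i-1$ and $k=2i-1$, and let $X=X_0$. Then $\mu$ induces a surjection $H_1(J^i_W(X))\to\Z/q$; let $J'$ be the corresponding covering. The morphism $T\to J^i_W(X)$ acts on first homology by the cylinder map $Z_*$, whose image lies in $\tN^{i-1}H^{2i-1}(X)$ \cite[Prop.~1.3]{voisinconiveau}. This image is killed by $\mu$, and so the morphism lifts.
\end{proof}

\begin{rem}
The smallest instance of Theorem~\ref{T:main} is explicit. The fourfold $X_0$ is a very general hypersurface section of the fivefold $v_0g_0+v_1g_1+v_2g_2=0$ in a $\PP^2$-bundle over $E\times(\PP^1)^3$. It contains a family of plane curves parametrized by the singular curve $Z_0$, and $\alpha_0\in H_3(X_0)$ is the tube which these curves sweep out over a loop through a singular point of $Z_0$. By Theorem~\ref{T:main} and \cite[Prop.~1.3]{voisinconiveau}, no family of one-cycles over a smooth projective base produces this class.
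\end{rem}

\end{document}
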